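\documentclass[12pt, reqno]{amsart}
\usepackage{amsfonts, amsthm, amsmath, amssymb}
\usepackage{hyperref}
\usepackage[margin=3.0cm]{geometry}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}

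\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{summary}{Summary of the contents}

\title[Morphisms to low degree hypersurfaces]{Morphisms from smooth projective varieties to low degree hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be any smooth projective variety of dimension $r$ in characteristic zero, and let $X\subset\PP^{n-1}$ be any smooth hypersurface of degree $d$. We prove that the morphisms $Y\to X$ given by a sufficiently positive line bundle form an integral scheme of the expected dimension, provided that $n>2d^r$. This bound is optimal for every $d$ and $r$.
\end{abstract}

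\maketitle
\thispagestyle{empty}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

A morphism from a projective variety $Y$ to a hypersurface $X\subset \PP^{n-1}$ of degree $d\geq 2$ is a solution of a large system of equations of degree $d$. When $n$ is large, one expects these equations to be independent and to define an irreducible variety. In this paper we determine how large $n$ must be for this to hold for all smooth $X$, all smooth $Y$ of a given dimension, and morphisms of all large degrees. We work throughout over an algebraically closed field $K$ of characteristic zero.

Most of what is known concerns curves. Browning and Vishe \cite{BV} used the circle method over $\FF_q(t)$ to study $\Mor_e(\PP^1,X)$ for an arbitrary smooth $X$, and Bilu and Browning \cite{BB} showed that this space is irreducible of the expected dimension when $n>2^d(d-1)$. Further developments include:
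\begin{itemize}
\item rational curves on complete intersections (Browning--Vishe--Yamagishi \cite{BVY});
\item curves of positive genus (Hase-Liu \cite{HL1}, Burel \cite{burel});
\item Birch's theorem over $\FF_q(t)$ for $n>2d(d-1)$ and large $q$ (Hase-Liu \cite{HL2}), with stronger results for sums of $d$th powers (Sawin \cite{sawin}, Hase-Liu \cite{HL3}).
\end{itemize}

The step from curves to surfaces was taken by Browning and Yamagishi \cite{BY}. They proved that $\Mor_e(\PP^2,X)$ is irreducible of the expected dimension if
\begin{equation}\label{eq:BY}
n>2^d(d-1)(de+1).
\end{equation}
Mishra \cite{mishra} extended this to $\Mor_e(\PP^r,X)$ in the range $n>2^d(d-1)\binom{de+r-1}{r-1}$. Both results also hold in characteristic greater than $d$, but for a given $X$ they reach only finitely many degrees $e$. For $e=1$, Beheshti and Riedl \cite{BR} had already treated the range $n>2\binom{d+r-1}{r}+r$ in characteristic zero. Forthcoming work of Hase-Liu on general projective sources, based on \cite{HL2}, is announced in \cite{mishra}. We have not seen a precise statement of it.

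Let $Y$ be a smooth projective variety of dimension $r\geq 1$ and let $L$ be a line bundle on $Y$. We write tensor products of line bundles additively. It will cost little to let $X\subset\PP^{n-1}$ be defined by a system $f=(f_1,\dots,f_R)$ of forms of degree $d$, the case of a hypersurface being $R=1$. Substitution into $f$ gives a map
\begin{equation}\label{eq:Phi}
\Phi_L: H^0(Y,L)^n\longrightarrow H^0(Y,dL)^R,\qquad g\longmapsto f(g).
\end{equation}
The morphisms $Y\to X$ that pull $\cO_X(1)$ back to $L$ are parameterised by the open subscheme $\Mor_L(Y,X)$ of the projectivisation of $\Phi_L^{-1}(0)$ on which $g_1,\dots,g_n$ have no common zero. Its {\em expected dimension} is
\[
\mu(L)=n\chi(Y,L)-R\chi(Y,dL)-1.
\]

\begin{remark}\label{r:nonempty}
If $L$ is globally generated and $n>Rd^r+r$, then $\Mor_L(Y,X)$ is non-empty. Indeed, suppose that $f$ vanishes on a subspace of $K^n$ of dimension $j\leq r$. To enlarge this subspace one needs a non-trivial common zero of $R\binom{d+j-1}{j}\leq Rd^r$ forms of positive degree in $n-j$ variables, and such a zero exists. Hence $X$ contains an $r$-plane, and $r+1$ general sections of $L$ map $Y$ to it.
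\end{remark}

The following is our main result, in which $\equiv$ denotes numerical equivalence.

\begin{theorem}\label{t:main}
Let $d\geq 2$ and let $Y$ be a smooth projective variety of dimension $r\geq 1$. Let $A$ be an ample line bundle and let $G_1,\dots,G_t$ be globally generated line bundles on $Y$, where $t\geq 0$. There exists $e_0$, depending only on these data, with the following property. Let $X\subset\PP^{n-1}$ be a smooth hypersurface of degree $d$ such that
\[
n>2d^r,
\]
and let $L$ be a line bundle such that
\begin{equation}\label{eq:L}
L\equiv eA+a_1G_1+\dots+a_tG_t
\end{equation}
for real numbers $e\geq e_0$ and $a_1,\dots,a_t\geq 0$. Then $\Mor_L(Y,X)$ is an integral local complete intersection of dimension $\mu(L)$.
\end{theorem}

\begin{corollary}\label{c:pic}
In the setting of Theorem \ref{t:main}, the morphisms $g:Y\to X$ for which $g^*\cO_X(1)$ is algebraically equivalent to $L$ form an irreducible scheme of dimension $\mu(L)+h^1(Y,\cO_Y)$.
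\end{corollary}

The condition on $n$ cannot be relaxed. In Proposition \ref{p:sharp} we shall see that the conclusion is false for $n=2d^r$ whenever $K_Y\cdot A^{r-1}>0$, and so for every $Y$ of general type. For $n=2d^r-2$ it is false for every $Y$.

Condition \eqref{eq:L} is satisfied by all large multiples of $A$. If $Y$ is toric or Fano, such as a Hirzebruch or del Pezzo surface, then the $G_j$ can be chosen to span the nef cone, and \eqref{eq:L} just says that $L-e_0A$ is nef. For any $Y$, and any closed cone in $N^1(Y)_\RR$ whose non-zero elements are ample, a suitable choice of the $G_j$ covers all but finitely many of the integral classes in that cone.

Theorem \ref{t:main} is a special case of a result that allows several equations and singularities, and which needs no lower bound on the degree when $Y=\PP^r$. Put
\begin{equation}\label{eq:sigma}
\sigma=\dim\{x\in K^n: f(x)=0,\ \rank \mathrm{Jac}_f(x)<R\},
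\end{equation}
so that $\sigma=0$ when $X$ is a smooth complete intersection.

\begin{theorem}\label{t:general}
Let $X\subset \PP^{n-1}$ be defined by $R$ forms of degree $d\geq 2$. Then $\Mor_L(Y,X)$ is an integral local complete intersection of dimension $\mu(L)$ in each of the following cases:
\begin{enumerate}
\item[(i)] $Y$ and $L$ are as in Theorem \ref{t:main}, with $e_0$ also allowed to depend on $R$, and $n-\sigma>2Rd^r$;
\item[(ii)] $Y=\PP^r$ with $r\geq 2$, $L=\cO(e)$ with $e\geq 1$, and
\[
n-\sigma>R\left(2d^r-\frac{d^{r-1}(d-1)}{e}\right).
\]
\end{enumerate}
\end{theorem}

In particular, in characteristic zero \eqref{eq:BY} can be replaced by $n>2d^2-d(d-1)/e$.

\medskip

We now outline the proof. For a linear functional $\alpha$ on the target of $\Phi_L$, let $c(\alpha)$ be the codimension of the critical locus of the form $\alpha\circ\Phi_L$. Over a finite field this number controls the exponential sum with frequency $\alpha$, by a theorem of Katz \cite{katz}. The idea of basing the circle method on this fact is due to Pugin \cite{pugin}, and it was developed in \cite{sawin,HL2,HL3}. We use a topological counterpart, in the spirit of the geometric circle method of Browning and Sawin \cite{BS}, which also detects reducedness. It reduces our theorems to showing that a general member of any $D$-dimensional cone of functionals satisfies $c(\alpha)>2D$. For a smooth hypersurface, we shall prove that
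\begin{equation}\label{eq:aim}
c(\alpha)\geq (1-o(1))\frac{nD}{d^r}\qquad (e\to\infty),
\end{equation}
uniformly for all cones.

To this end we filter sections by their order of vanishing along a general divisor $H$. The $D$ parameters of the cone are then distributed among the graded pieces. By sending parameters to infinity, we show that the pieces of order divisible by $d$ make independent contributions to $c(\alpha)$, each governed by the same problem on $H$. The closest precedent for this step is a weighted degeneration of Hase-Liu \cite{HL2}, which extracts independent copies of $\nabla f$ from a single functional on $\PP^1$. By moving $H$, we next show that these pieces carry almost a proportion $1/d$ of the parameters, or more. This allows an induction on $r$, at the cost of a bounded additive error.

The additive error is fatal when $D$ is bounded, and here we argue differently. If $c(\alpha)$ is also bounded, then the tangent space to the cone is detected on a finite subscheme of $Y$ of bounded length. Since $Y$ is smooth, this subscheme embeds in $\PP^r$, where \eqref{eq:aim} can be proved with no loss by working in general coordinates.

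\begin{summary}
Section \ref{s:prelim} records the standard facts that we need. In Section \ref{s:reduce} we deduce the results above from a dimension estimate, Theorem \ref{t:slope}, and we show that Theorem \ref{t:main} is optimal. Section \ref{s:tools} contains the degeneration argument and the estimate for restriction to a general divisor. These are combined in Section \ref{s:proof} to prove Theorem \ref{t:slope}.
\end{summary}

\section{Preliminary facts about forms and line bundles}\label{s:prelim}

The integers $d\geq 2$ and $R\geq 1$ are fixed from now on. A {\em cone} is a non-empty Zariski closed subset of a finite-dimensional $K$-vector space that is stable under scalar multiplication. A {\em general} point is one in a suitable dense Zariski open set.

\subsection*{Critical loci}
For a form $F$ of degree $d$ on a vector space $E$, let $\Crit(F)\subset E$ be the cone on which $\nabla F=0$, and put $c(F)=\codim\Crit(F)$.

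\begin{lemma}\label{l:c}
The following hold.
\begin{enumerate}
\item[(i)] If $\varphi:E'\to E$ is linear, then $c(F\circ\varphi)\leq \codim \varphi^{-1}(\Crit F)\leq c(F)$.
\item[(ii)] If $F$ and $F'$ involve disjoint sets of variables, then $c(F+F')=c(F)+c(F')$.
\item[(iii)] For each $k$, the forms with $c(F)\leq k$ make up a closed set.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the chain rule and the affine dimension theorem, since every component of $\Crit(F)$ contains $0$. Part (ii) is clear. Part (iii) is the upper semicontinuity of fibre dimension for the projectivised critical loci.
\end{proof}

Over $\CC$, the manifold $\{F=1\}$ is diffeomorphic to the Milnor fibre of $F$ at the origin \cite[Lemma 9.4]{milnor}. The theorem of Kato and Matsumoto \cite{KM} therefore reads as follows.

\begin{lemma}\label{l:KM}
If $K=\CC$ and $c(F)\geq 2$, then $\{F=1\}$ is $(c(F)-2)$-connected.
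\end{lemma}

\subsection*{Ranks in families}
We shall make repeated use of the next observation.

\begin{lemma}\label{l:diff}
Let $\psi_\tau$ be a linear map depending algebraically on a point $\tau$ of a smooth variety, and suppose that its rank is maximal at $\tau_0$. Let $\psi'$ be its derivative along a tangent vector at $\tau_0$. Then $\psi'(\ker\psi_{\tau_0})\subset\im\psi_{\tau_0}$.
\end{lemma}

\begin{proof}
The kernels form a vector bundle near $\tau_0$. Extend an element of $\ker\psi_{\tau_0}$ to a local section $v(\tau)$ and differentiate the identity $\psi_\tau(v(\tau))=0$.
\end{proof}

Let $B\subset W^*$ be an irreducible cone in the dual of a vector space $W$. For a subspace $W'\subset W$, we write $\rho_B(W')$ for the dimension of the image of $B$ under restriction to $W'$. By generic smoothness,
\begin{equation}\label{eq:rho}
\rho_B(W')=\max_\alpha\ \rank\left(T_\alpha B\to (W')^*\right),
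\end{equation}
where $\alpha$ runs over the smooth points of $B$. Suppose that $W'=W'_\tau$ is the image of a linear map that depends on a point $\tau$ of an irreducible variety. Then the rank in \eqref{eq:rho} is lower semicontinuous in $(\alpha,\tau)$. At a general pair $(\alpha,\tau)$ it therefore equals $\rho_B(W'_\tau)$, and it also equals the largest value taken when $\alpha$ is held fixed and $\tau$ varies.

\subsection*{Bounded pairs}
Let $\nu\in\NN$. A {\em $\nu$-pair} of dimension $r$ consists of a smooth projective scheme $Y$ of pure dimension $r\geq 0$, possibly disconnected or empty, and a very ample line bundle $A$ such that $A^r\leq\nu$ and $\nu A-K_Y$ is ample. A line bundle $G$ is {\em $\nu$-small} if it is globally generated and $\nu A-G$ is nef. We write $M\succeq m$ to mean that $M-mA$ is nef.

For a $\nu$-pair, the Kodaira vanishing theorem gives
\begin{equation}\label{eq:kodaira}
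H^i(Y,M)=0\qquad\text{if $i>0$ and $M\succeq\nu$.}
\end{equation}
Hence $M$ is globally generated if $M\succeq\nu+r$, by Castelnuovo--Mumford regularity \cite[Thm.~1.8.5]{laz}. Taking hyperplane sections and using induction on $r$, we also have
\begin{equation}\label{eq:h0}
h^0(Y,mA)\leq\nu(m+1)^r\qquad (m\geq 0).
\end{equation}
Finally, suppose that $r\geq 1$, that $G$ is $\nu$-small, and that $h$ is a general member of a base point free subspace of $H^0(Y,G)$. Then $H=\{h=0\}$ is smooth of pure dimension $r-1$, by Bertini's theorem. Since $A^{r-1}\cdot G\leq\nu^2$ and $K_H=(K_Y+G)|_H$, we see that $(H,A|_H)$ is a $2\nu^2$-pair, and $\nu$-small line bundles restrict to $2\nu^2$-small ones.

\section{Reduction to a dimension estimate}\label{s:reduce}

By a {\em system} we mean a map $\Phi:E\to W$ between finite-dimensional vector spaces whose coordinates are forms of degree $d$. For $\alpha\in W^*$ and an irreducible cone $B\subset W^*$, we put
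\[
c(\alpha)=c(\alpha\circ\Phi),\qquad c(B)=\max_{\alpha\in B}c(\alpha).
\]
By Lemma \ref{l:c}(iii), the maximum is attained at a general point of $B$.

\begin{definition}
The system $\Phi$ has {\em slope at least $b$} if $c(B)\geq b\dim B$ for every irreducible cone $B\subset W^*$.
\end{definition}

For $b>0$ this says that $\dim\{\alpha:c(\alpha)\leq k\}\leq k/b$ for all $k\geq 0$. We begin with the system that defines $X$.

\begin{lemma}\label{l:f}
Let $f:K^n\to K^R$ be a system with $n-\sigma\geq R$, in the notation of \eqref{eq:sigma}. Then $f$ has slope at least $(n-\sigma)/R$.
\end{lemma}

\begin{proof}
Let $B\subset K^R$ be an irreducible cone of dimension $D\geq 1$. The set of pairs $(\lambda,x)$ with $\lambda\in B$ and $x\in\Crit(\lambda\cdot f)$ has a component that dominates $B$, with general fibre of dimension $n-c(B)$. On this component we have $\lambda\cdot f(x)=0$, by Euler's identity. Differentiating along a tangent vector $(\lambda',x')$ gives $\lambda'\cdot f(x)=0$. By generic smoothness it follows that, for general $\lambda$, some component $Z$ of $\Crit(\lambda\cdot f)$ of dimension $n-c(B)$ is mapped by $f$ into $(T_\lambda B)^\perp$. The latter space has dimension $R-D$. Now $Z\cap f^{-1}(0)$ contains $0$ and has dimension at most $\sigma$. Thus $n-c(B)\leq \sigma+R-D$, and so
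\[
c(B)\geq n-\sigma-R+D\geq (n-\sigma)D/R. \qedhere
\]
\end{proof}

The next result plays the role of the circle method.

\begin{proposition}\label{p:circle}
Suppose that a system $\Phi:E\to W$ has slope at least $b>2$. Then the scheme $\Phi^{-1}(0)$ is an integral complete intersection of codimension $\dim W$.
\end{proposition}

\begin{proof}
Neither the hypothesis nor the conclusion is affected by an extension of algebraically closed fields, so we may take $K=\CC$. All homology and cohomology groups have integer coefficients. Let $N=\dim E$ and $w=\dim W$, where we may assume that $w\geq 1$. Put $M=\Phi^{-1}(0)$ and $U=E\setminus M$, and consider the complex manifold
\[
\cZ=\{(g,\alpha)\in E\times W^*:\alpha(\Phi(g))=1\}.
\]
By Euler's identity, the projection $p:\cZ\to W^*\setminus 0$ is a submersion with fibres of complex dimension $N-1$. These fibres are non-empty and connected by Lemma \ref{l:KM}, since $c(\alpha)\geq 3$ for $\alpha\neq 0$.

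Let $\cF_j=R^{2N-2-j}p_!\ZZ$. By base change and Poincar\'e duality, the stalk of $\cF_j$ at $\alpha$ is $H_j(p^{-1}(\alpha))$. The trace map identifies $\cF_0$ with $\ZZ$. For $j\geq 1$, Lemma \ref{l:KM} shows that $\cF_j$ is supported on $\{c(\alpha)\leq j+1\}$, which has real dimension at most $2(j+1)/b<j+1$. Hence $H^a_c(W^*\setminus 0,\cF_j)=0$ for $a>j\geq 1$. In the Leray spectral sequence, the rows with $j\geq 1$ are therefore confined to total degrees at most $2N-2$. Consequently the trace map
\[
H^{2N-2+a}_c(\cZ)\longrightarrow H^a_c(W^*\setminus 0)
\]
is an isomorphism for $a\geq 1$. By Poincar\'e duality, $p_*$ is an isomorphism on $H_i$ for $i\leq 2w-1$.

The projection $\cZ\to U$ is a bundle of affine spaces. So are the projections of the quadric $\{(y,\alpha)\in W\times W^*:\alpha(y)=1\}$ to $W\setminus 0$ and to $W^*\setminus 0$. All three are thus homotopy equivalences. Since $\Phi\times\mathrm{id}$ maps $\cZ$ to this quadric, we deduce that
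\begin{equation}\label{eq:iso}
\Phi_*:H_i(U)\xrightarrow{\ \sim\ }H_i(W\setminus 0)=H_i(S^{2w-1})\qquad (i\leq 2w-1).
\end{equation}

Every component of $M$ has codimension between $1$ and $w$. Let $k$ be the least codimension that occurs. By Alexander duality, $H_{2k-1}(U)\cong H^{2N-2k}_c(M)$ is the free abelian group on the components of codimension $k$, with a basis given by small linking spheres. Thus \eqref{eq:iso} forces $k=w$, and it forces $M$ to be irreducible.

Let $\Sigma$ be an affine subspace of dimension $w$ that meets $M_{\mathrm{red}}$ transversally at a smooth point $g$. The linking sphere is a small sphere about $g$ in $\Sigma$. Its image in $H_{2w-1}(W\setminus 0)=\ZZ$ is the local degree of the holomorphic map $\Phi|_\Sigma$ at $g$, which is the length of $M\cap \Sigma$ at $g$. This length is $1$, by \eqref{eq:iso}. Hence $\Phi$ is a submersion at $g$, and $M$ is generically reduced. Being a complete intersection, it is reduced.
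\end{proof}

It remains to compare the slope of the system $\Phi_L$ in \eqref{eq:Phi} with that of $f$. The following estimate is proved in Section \ref{s:proof}.

\begin{theorem}\label{t:slope}
Let $f:K^n\to K^R$ be a system of slope at least $b>0$.
\begin{enumerate}
\item[(i)] Let $(Y,A)$ be a $\nu$-pair of dimension $r$, let $G_1,\dots,G_t$ be $\nu$-small line bundles and let $0<\eta<1$. There exists $e_0=e_0(r,\nu,t,\eta,d,R)$ such that $\Phi_L$ has slope at least $(1-\eta)b/d^r$ whenever
\begin{equation}\label{eq:adm}
L=eA+e_1G_1+\dots+e_tG_t
\end{equation}
for integers $e\geq e_0$ and $e_1,\dots,e_t\geq 0$.
\item[(ii)] Let $Y=\PP^r$ and $L=\cO(e)$, with $r,e\geq 1$. Then $\Phi_L$ has slope at least $b/d^r$. If $r\geq 2$, it has slope at least $b/(d^r-\theta/e)$, where $\theta=\frac12 d^{r-1}(d-1)$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:general}]
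It suffices to prove Theorem \ref{t:general}. By Lemma \ref{l:f} we may take $b=(n-\sigma)/R$. In case (ii), Theorem \ref{t:slope}(ii) shows at once that $\Phi_L$ satisfies the hypothesis of Proposition \ref{p:circle}.

In case (i) we may replace $A$ by a very ample multiple, and then include $A$ among the $G_j$. Choose $\nu_0$ so that $(Y,A)$ is a $\nu_0$-pair. We may write $L\equiv(e'+\nu_0+r)A+\sum a_jG_j$, where $e'$ is a large integer and $a_j\geq 0$. The line bundle
\[
G=L-e'A-\sum_j\lfloor a_j\rfloor G_j
\]
satisfies $G\succeq\nu_0+r$, so it is globally generated. Moreover $(\nu_0+r)A+\sum G_j-G$ is nef. Hence $G,G_1,\dots,G_t$ are all $\nu$-small for some $\nu\geq\nu_0$ that is independent of $L$. Thus $L$ has the shape \eqref{eq:adm}, with $t+1$ in place of $t$. Since $b\geq 2d^r+1/R$, the choice $\eta=1/(3Rd^r)$ gives $(1-\eta)b/d^r>2$. By Theorem \ref{t:slope}(i), Proposition \ref{p:circle} applies once $e'$ exceeds a bound that is independent of $n$ and $X$.

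In both cases $L$ is globally generated, and neither $L$ nor $dL$ has higher cohomology. Thus $\Phi_L^{-1}(0)$ is an integral complete intersection of dimension $\mu(L)+1$. The open subscheme $\Mor_L(Y,X)$ of its projectivisation is non-empty by Remark \ref{r:nonempty}, because $n>R(d^r+d^{r-1})\geq Rd^r+r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:pic}]
Let $P$ be the connected component of $\Pic(Y)$ containing $L$. It is irreducible of dimension $h^1(Y,\cO_Y)$, and the preceding proof applies to each of its points. Choose a Poincar\'e bundle. By cohomology and base change, the projectivised cones $\Phi_{L'}^{-1}(0)$, for $L'\in P$, are the fibres of a closed subscheme $Q$ of a projective bundle over $P$, which is locally defined by $\chi(Y,dL)$ equations. Every component of $Q$ has dimension at least $\mu(L)+\dim P$, and every fibre is irreducible of dimension $\mu(L)$. Hence every component contains the general fibre, and $Q$ is irreducible of dimension $\mu(L)+\dim P$. The scheme in the corollary is a non-empty open subscheme of $Q$.
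\end{proof}

Large linear subspaces account for the threshold $2d^r$, as we now show.

\begin{proposition}\label{p:sharp}
Let $A$ be an ample line bundle on a smooth projective variety $Y$ of dimension $r\geq 1$. Let $X\subset\PP^{n-1}$ be the Fermat hypersurface of degree $d$, where $2r+2\leq n\leq 2d^r$. Assume that $n\leq 2d^r-2$ or that $K_Y\cdot A^{r-1}>0$. Then $\dim\Mor_{eA}(Y,X)>\mu(eA)$ for all large $e$.
\end{proposition}

\begin{proof}
On grouping the variables in pairs, we see that $X$ contains a linear space $\PP^{k-1}$ with $k=\lfloor n/2\rfloor\geq r+1$. For large $e$, the space $\Mor_{eA}(Y,\PP^{k-1})$ is non-empty and has dimension $k\chi(Y,eA)-1$. This exceeds $\mu(eA)$ by
\[
\chi(Y,deA)-\lceil n/2\rceil\chi(Y,eA).
\]
If $\lceil n/2\rceil<d^r$, then this is positive for large $e$, by the Riemann--Roch theorem. If $\lceil n/2\rceil=d^r$, then it equals
\[
(d^r-d^{r-1})\frac{K_Y\cdot A^{r-1}}{2(r-1)!}\,e^{r-1}+O(e^{r-2}),
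\]
which is again positive for large $e$.
\end{proof}

\section{Degeneration and a restriction estimate}\label{s:tools}

\subsection{Degeneration}
Let $\Phi:E\to W$ be a system, and let $E'\subset E$ and $W'\subset W$ be subspaces. We say that $\Phi$ {\em induces} a system $\overline\Phi:E/E'\to W/W'$ if $\Phi(x+y)-\Phi(x)\in W'$ for all $x\in E$ and $y\in E'$. For an irreducible cone $B\subset W^*$, we put
\[
c(B;E')=\max_{\alpha\in B}c(\alpha\circ\Phi|_{E'}).
\]

\begin{lemma}\label{l:degen}
Let $E=E_0\supset E_1\supset\dots\supset E_J$ be subspaces. For $0\leq j<J$, let $W_j'\subset W_j$ be subspaces of $W$ such that $\Phi$ maps $E_j$ to $W_j$ and induces a system $E_j/E_{j+1}\to W_j/W_j'$ of slope at least $b>0$. Then every irreducible cone $B\subset W^*$ satisfies
\[
c(B)\geq c(B;E_J)+b\sum_{0\leq j<J}\left(\rho_B(W_j)-\rho_B(W_j')\right).
\]
\end{lemma}

\begin{proof}
It is enough to prove that
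\begin{equation}\label{eq:step}
c(B)\geq c(B;E')+b\delta,\qquad\text{where }\delta=\dim B-\rho_B(W'),
\end{equation}
whenever $\Phi$ induces a system $\overline\Phi:E/E'\to W/W'$ of slope at least $b$. Indeed, we may then apply \eqref{eq:step} to $\Phi:E_j\to W_j$ and the closure of the image of $B$ in $W_j^*$, and sum over $j$.

Choose $\alpha\in B$ with $c(\alpha\circ\Phi|_{E'})=c(B;E')$. The set
\[
\Gamma=\{\gamma\in(W/W')^*:\alpha+\gamma\in B\}
\]
is a translate of a non-empty fibre of $B\to (W')^*$, so it has a component $\Gamma_0$ of dimension at least $\delta$. Let $\cG\subset\AA^1\times(W/W')^*$ be the closure of
\[
\{(\tau,\tau^d\gamma):\tau\neq 0,\ \gamma\in\Gamma_0\}.
\]
This is irreducible of dimension at least $\delta+1$. It contains $(0,0)$ and is stable under the maps $(\tau,\gamma)\mapsto(\lambda\tau,\lambda^d\gamma)$. Its fibre $\cG_0$ over $\tau=0$ is therefore a cone of dimension at least $\delta$.

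Write $E=E''\oplus E'$. For $(\tau,\gamma)\in\cG$, define a form on $E$ by
\[
F_{\tau,\gamma}(x,y)=\alpha(\Phi(\tau x+y))+\gamma(\overline\Phi(x))\qquad(x\in E'',\ y\in E').
\]
If $\tau\neq 0$, then $F_{\tau,\gamma}(x,y)=(\alpha+\tau^{-d}\gamma)(\Phi(\tau x+y))$ and $\alpha+\tau^{-d}\gamma\in B$, whence $c(F_{\tau,\gamma})\leq c(B)$. By Lemma \ref{l:c}(iii) this inequality persists at $\tau=0$, where the variables separate. Lemma \ref{l:c}(ii) now gives
\[
c(B;E')+c(\gamma\circ\overline\Phi)\leq c(B)
\]
for all $\gamma\in\cG_0$. Since $\overline\Phi$ has slope at least $b$, some $\gamma\in\cG_0$ satisfies $c(\gamma\circ\overline\Phi)\geq b\delta$. This proves \eqref{eq:step}.
\end{proof}

\subsection{Restriction estimate}
Let $(Y,A)$ be a $\nu$-pair. For a line bundle $M$ on $Y$, write $W(M)=H^0(Y,M)^R$. Given a subspace $\cT\subset W(M)^*$, a line bundle $G$ and a section $h\in H^0(Y,G)$, we put
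\[
\cT_i=\{\beta\in\cT:\beta(h^iW(M-iG))=0\},\qquad\delta_i=\dim\cT_{i+1}-\dim\cT_i,
\]
for $i\geq 0$. Thus $0=\cT_0\subset\cT_1\subset\cdots$. The second inequality below is a rough analogue of Green's hyperplane restriction theorem \cite{green}.

\begin{lemma}\label{l:restrict}
For $0<\eta<1$ there exists $m_0=m_0(r,\nu,\eta)$ with the following property. Let $(Y,A)$ be a $\nu$-pair of dimension $r$, let $G$ be $\nu$-small and let $\Lambda\subset H^0(Y,G)$ be a base point free subspace. Let $\cT\subset W(M)^*$ be a subspace, and let $i\geq 0$ satisfy $M-iG\succeq m_0$. Then, for general $h\in\Lambda$, we have
\begin{equation}\label{eq:restrict}
\delta_{i+1}\geq(1-\eta)\delta_i\qquad\text{and}\qquad\delta_i\leq\eta\dim\cT.
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $r$. If $r=0$, then $h$ has no zeros and every $\delta_i$ vanishes. Let $r\geq 1$, put $H=\{h=0\}$, and suppose that $m_0\geq\max\{3\nu,m_0(r-1,2\nu^2,\eta)\}$. For $j\in\{i,i+1\}$, it follows from \eqref{eq:kodaira} that
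\[
W(M-jG)/hW(M-(j+1)G)=H^0(H,M-jG)^R.
\]
Each $\beta\in\cT_{j+1}$ defines a functional $v\mapsto\beta(h^jv)$ on this quotient, which is zero precisely when $\beta\in\cT_j$. These functionals form a space $\cK_j$ of dimension $\delta_j$.

We claim that composition with multiplication by any $h'\in\Lambda$ maps $\cK_i$ into $\cK_{i+1}$. The space $\cT_{i+1}$ is the kernel of the map
\[
\cT\to W(M-(i+1)G)^*,\qquad \beta\mapsto\beta(h^{i+1}\,\cdot\,),
\]
whose rank is maximal because $h$ is general. Apply Lemma \ref{l:diff} in the direction $h'$, and divide by $i+1$. For each $\beta\in\cT_{i+1}$ we obtain $\beta'\in\cT$ such that
\[
\beta(h^ih'v)=\beta'(h^{i+1}v)\qquad\text{for all }v\in W(M-(i+1)G).
\]
The left hand side vanishes when $h$ divides $v$. Hence $\beta'\in\cT_{i+2}$, which proves the claim.

Now apply the second inequality in \eqref{eq:restrict}, with index $0$, to the $2\nu^2$-pair $(H,A|_H)$, the restriction of $\Lambda$ and the space $\cK_i$. It shows that, for general $h'$, the map $\cK_i\to\cK_{i+1}$ has a kernel of dimension at most $\eta\delta_i$. This gives the first inequality in dimension $r$.

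For the second, choose an integer $k\geq 2/\eta$ and then $0<\eta'\leq\eta$ with $(1-\eta')^k\geq\frac12$. Since $\nu A-G$ is nef, we can enlarge $m_0$ so that the first inequality holds with $\eta'$ at each of the indices $i,\dots,i+k-1$. Then
\[
\dim\cT\geq\delta_i+\dots+\delta_{i+k-1}\geq k\delta_i/2\geq\delta_i/\eta. \qedhere
\]
\end{proof}

\begin{corollary}\label{c:restrict}
Let $(Y,A)$ and $G$ be as in Lemma \ref{l:restrict}, and let $B\subset W(M)^*$ be an irreducible cone. For general $h\in H^0(Y,G)$, the numbers
\[
\delta_i=\rho_B\left(h^iW(M-iG)\right)-\rho_B\left(h^{i+1}W(M-(i+1)G)\right)
\]
satisfy $\delta_{i+1}\geq(1-\eta)\delta_i$ and $\delta_i\leq\eta\dim B$, for any given $i\geq 0$ with $M-iG\succeq m_0(r,\nu,\eta)$.
\end{corollary}

\begin{proof}
Take a general pair $(\alpha,h)$ and put $\cT=T_\alpha B$. By the discussion following \eqref{eq:rho}, the numbers in the statement are the generic values of the numbers $\delta_i$ attached to $\cT$.
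\end{proof}

\section{Proof of Theorem \ref{t:slope}}\label{s:proof}

We first treat projective space. We then use it to handle cones of bounded dimension on an arbitrary $Y$, and finish with the induction on $r$.

\subsection{Projective space}
Here we prove part (ii). Let $S=K[x_0,\dots,x_r]$, so that $\Phi_L$ maps $S_e^n$ to $W=S_{de}^R$. Let $B\subset W^*$ be an irreducible cone. Fix a monomial order with $x_0<\dots<x_r$. For a monomial $m$ of degree $de$, let $W_{\leq m}$ be the space of tuples that involve only monomials $\leq m$, and define $W_{<m}$ similarly. Put
\[
\delta(m)=\rho_B(W_{\leq m})-\rho_B(W_{<m}),
\]
so that $\sum_m\delta(m)=\dim B$.

Filter $S_e^n$ in the same way. If $g\in S_e^n$ involves only monomials $\leq s$, and the coefficient of $s$ is $g_s\in K^n$, then $f(g)\in W_{\leq s^d}$ and the coefficient of $s^d$ in $f(g)$ is $f(g_s)$. The induced system on each graded piece is therefore $f$ itself, and Lemma \ref{l:degen} gives
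\begin{equation}\label{eq:powers}
c(B)\geq b\sum_{\deg s=e}\delta(s^d).
\end{equation}

We claim that, after a general linear change of coordinates,
\begin{equation}\label{eq:borel}
\delta(mx_i/x_{i-1})\leq\delta(m)\qquad\text{whenever }x_{i-1}\mid m.
\end{equation}
This is a form of Galligo's theorem on generic initial ideals (see \cite{green}), and the usual proof applies. Choose a general pair $(\alpha,\gamma)\in B\times\mathrm{GL}_{r+1}$, so that the rank of $T_\alpha B$ on $\gamma W_{\leq m}$ is maximal for every $m$. Change coordinates so that $\gamma=1$. Let $N=(T_\alpha B)^\perp\subset W$, and let $N_m\subset K^R$ be the space of coefficients of $m$ in elements of $N\cap W_{\leq m}$. Then $\delta(m)=R-\dim N_m$, by \eqref{eq:rho}. Apply Lemma \ref{l:diff} to the maps $W_{\leq m}\to W/N$ given by $v\mapsto\gamma v$, in the direction of the derivation $\xi=x_i\,\partial/\partial x_{i-1}$. For $v\in N\cap W_{\leq m}$, it provides $v'\in N$ with $v'-\xi v\in W_{\leq m}$. Put $m'=mx_i/x_{i-1}>m$. Then $v'\in W_{\leq m'}$, and its coefficient of $m'$ is a positive integer multiple of the coefficient of $m$ in $v$. Thus $N_m\subset N_{m'}$, which is \eqref{eq:borel}.

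Label the monomial $x_0^{a_0}\cdots x_r^{a_r}$ by the vector $u$ with $u_i=a_i+\dots+a_r$ for $1\leq i\leq r$. The monomials of degree $k$ then correspond to
\[
\Delta(k)=\{u\in\ZZ^r:k\geq u_1\geq\dots\geq u_r\geq 0\},
\]
and multiplication by $x_i/x_{i-1}$ increases $u_i$ by $1$. If $u'\leq u$ componentwise in $\Delta(de)$, one can pass from $u$ to $u'$ inside $\Delta(de)$ by repeatedly lowering the last coordinate at which they differ. So \eqref{eq:borel} says that $\delta$ is non-increasing in the componentwise order.

For $u\in\Delta(de)$, the vector $\lfloor u/d\rfloor$ of integer parts lies in $\Delta(e)$, and $\delta(u)\leq\delta(d\lfloor u/d\rfloor)$. Hence
\begin{equation}\label{eq:omega}
\dim B\leq\sum_{v\in\Delta(e)}\omega(v)\delta(dv),\qquad\omega(v)=\#\{u\in\Delta(de):\lfloor u/d\rfloor=v\}.
\end{equation}
Since $\omega(v)\leq d^r$, it follows from \eqref{eq:powers} that $c(B)\geq b\dim B/d^r$.

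Suppose now that $r\geq 2$. If $v_1=v_2$ or $v_1=e$, then $\omega(v)\leq\frac12d^{r-1}(d+1)=d^r-\theta$. Fix $v_2,\dots,v_r$ and let $v_1$ run from $v_2$ to $e$. There are at most $e+1$ terms $\delta(dv)$ and they are non-increasing, so those with $v_1\in\{v_2,e\}$ make up at least $1/e$ of their sum. The sum in \eqref{eq:omega} is therefore at most $(d^r-\theta/e)\sum_v\delta(dv)$. Together with \eqref{eq:powers}, this completes the proof of part (ii).

\subsection{Cones of bounded dimension}
The second step of the next proof adapts the standard description of tangent spaces to catalecticant varieties \cite{IK}.

\begin{lemma}\label{l:small}
Let $(Y,A)$ be a $\nu$-pair of dimension $r\geq 1$ and let $D_0\in\NN$. Let $L=eA$, where $e$ is sufficiently large in terms of $r,\nu,D_0,d$ and $R$. Then every irreducible cone $B\subset W(dL)^*$ of dimension $D\leq D_0$ satisfies $c(B)\geq bD/d^r$.
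\end{lemma}

\begin{proof}
We may suppose that $c(B)\leq bD_0$. Put $\ell=R(d-1)D_0$ and $m=e-2\ell$, and assume that
\[
m\geq\max\left\{m_0\left(r,\nu,\tfrac{1}{D_0+1}\right),\ \nu+2r\ell,\ \nu(2\ell)^r\right\}.
\]
Let $h\in H^0(Y,A)$ be general, and let $\cR_j=h^{-j}H^0(Y,jA)$ for $j\geq 0$. These spaces form an increasing, multiplicative filtration of the coordinate ring of $\{h\neq 0\}$. We regard $\Phi_L$ as a map $\cR_e^n\to\cR_{de}^R$. Corollary \ref{c:restrict}, with $M=deA$ and $G=A$, gives $\delta_i=0$ for $0\leq i<de-m$. Hence
\begin{equation}\label{eq:full}
\rho_B(\cR_m^R)=D.
\end{equation}

\smallskip
\noindent{\em Step 1.} We show that for any $\alpha\in B$ and $z\in\cR_1$, there is a non-zero polynomial $P\in K[T]$ of degree at most $\ell$ such that
\begin{equation}\label{eq:P}
\alpha\left(P(z)\cR_{e-\ell}^R\right)=0.
\end{equation}
Let $\cN$ be the set of vectors $p\in K[T]^R$ of degree at most $(d-1)D_0$ for which $\alpha(p(z)v)=0$ for all $v\in\cR_e$. Suppose that $\cN$ does not span $K(T)^R$. Then some non-zero $\lambda\in K[T]^R$ is orthogonal to $\cN$. Let $\lambda_0\in K^R\setminus 0$ be its leading coefficient. Since $c(\lambda_0\cdot f)\geq b$, there is a subspace $V\subset K^n$ of dimension at least $b$ that meets $\Crit(\lambda_0\cdot f)$ only at $0$.

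Let $g\in V\otimes K[T]$ have degree at most $D_0$, and suppose that $g(z)\in\Crit(\alpha\circ\Phi_L)$. This means that $(\partial_if)(g)\in\cN$ for $1\leq i\leq n$, so that $\lambda\cdot(\partial_if)(g)=0$ in $K[T]$. If $g$ were non-zero, its leading coefficient would lie in $\Crit(\lambda_0\cdot f)$. Hence $g=0$. Applying Lemma \ref{l:c}(i) to the linear map $g\mapsto g(z)$, we obtain $c(\alpha)\geq b(D_0+1)$, which is a contradiction.

Thus $\cN$ contains the rows of an $R\times R$ matrix with non-zero determinant $P$, and $\deg P\leq\ell$. By Cramer's rule, the product of $P$ with any unit vector is a combination of these rows, with coefficients of degree at most $\ell$. This gives \eqref{eq:P}.

\smallskip
\noindent{\em Step 2.} Choose $y_1,\dots,y_r\in H^0(Y,A)$ so that $h,y_1,\dots,y_r$ have no common zero, and put $z_i=y_i/h$. Let $\alpha\in B$ be general and let $P_i$ satisfy \eqref{eq:P} for $z=z_i$. We claim that
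\begin{equation}\label{eq:P2}
\beta\left(P_i(z_i)^2\cR_m^R\right)=0\qquad\text{for all }\beta\in T_\alpha B.
\end{equation}
Consider the map $P\mapsto\alpha(P(z_i)\,\cdot\,)$ from polynomials of degree at most $\ell$ to the dual of $\cR_{e-\ell}^R$. It depends linearly on $\alpha$, and its rank is maximal at our general point of $B$. By Lemma \ref{l:diff}, there is a polynomial $\widetilde P$ of degree at most $\ell$ such that $\beta(P_i(z_i)v)=\alpha(\widetilde P(z_i)v)$ for all $v\in\cR_{e-\ell}^R$. Take $v=P_i(z_i)v'$ with $v'\in\cR_m^R$. Since $\widetilde P(z_i)v'\in\cR_{e-\ell}^R$, the right hand side vanishes by \eqref{eq:P}. This proves \eqref{eq:P2}.

\smallskip
\noindent{\em Step 3.} Let $k_i=2\deg P_i$ and $Q_i=h^{k_i}P_i(z_i)^2\in H^0(Y,k_iA)$. On $\{h=0\}$, the section $Q_i$ is a non-zero constant multiple of $y_i^{k_i}$. The zero scheme $\Theta$ of $Q_1,\dots,Q_r$ is therefore disjoint from this ample divisor. So $\Theta$ is finite, possibly empty, and its length is $k_1\cdots k_rA^r\leq m$.

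The Koszul complex on the $Q_i$ resolves $\cO_\Theta$. Since $m-\sum k_i\geq\nu$, it follows from \eqref{eq:kodaira} that every section of $mA$ that vanishes on $\Theta$ lies in $\sum_iQ_iH^0(Y,(m-k_i)A)$. By \eqref{eq:P2}, the restriction to $\cR_m^R$ of any $\beta\in T_\alpha B$ therefore vanishes on the kernel of $\cR_m^R\to H^0(\cO_\Theta)^R$.

Let $z_1',\dots,z_r'\in\cR_1$ be general. Since $Y$ is smooth of dimension $r\geq 1$ and $A$ is very ample, these functions separate the points of $\Theta$ and give local coordinates at each of them. They thus embed $\Theta$ in $\AA^r$. As $\Theta$ has length at most $m$, the polynomials of degree at most $m$ in $z_1',\dots,z_r'$ surject onto $H^0(\cO_\Theta)$. Consequently, any $\beta\in T_\alpha B$ that kills all $R$-tuples of such polynomials must kill $\cR_m^R$. It is then zero, by \eqref{eq:full} and \eqref{eq:rho}.

The substitution $(x_0,\dots,x_r)\mapsto(1,z_1',\dots,z_r')$ gives linear maps $S_e^n\to\cR_e^n$ and $S_{de}^R\to\cR_{de}^R$ that commute with $f$. By the previous paragraph, the closure $B'$ of the image of $B$ in $(S_{de}^R)^*$ has dimension $D$. Lemma \ref{l:c}(i) and part (ii) of Theorem \ref{t:slope} now give $c(B)\geq c(B')\geq bD/d^r$.
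\end{proof}

\subsection{Induction on the dimension}
We now prove part (i). If $r=0$, then $\Phi_L$ is a direct sum of copies of $f$, and Lemma \ref{l:degen} shows that it has slope at least $b$. Let $r\geq 1$ and assume the result in dimension $r-1$. Choose $0<\ve<1$ so that
\begin{equation}\label{eq:eps}
(1-\ve)^{d+1}\left(1-\ve-(t+1)d\ve\right)\geq 1-\eta,
\end{equation}
and fix an integer
\[
e_*\geq\max\{\nu,\ m_0(r,\nu,\ve),\ e_0(r-1,2\nu^2,t,\ve,d,R)\}.
\]
Call a line bundle {\em admissible} if it has the shape \eqref{eq:adm} with $e\geq e_*$.

Suppose that $L=L'+JG$, where $L'$ is admissible, $G\in\{A,G_1,\dots,G_t\}$ and $J\geq 1$. Let $B\subset W(dL)^*$ be an irreducible cone. Let $h\in H^0(Y,G)$ be general, with divisor $H$, and let $\delta_i$ be as in Corollary \ref{c:restrict} for $M=dL$. Let $B'\subset W(dL')^*$ be the closure of the image of $B$ under $\alpha\mapsto\alpha(h^{dJ}\,\cdot\,)$. Then
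\begin{equation}\label{eq:loss}
\dim B-\dim B'=\sum_{0\leq i<dJ}\delta_i.
\end{equation}
We apply Lemma \ref{l:degen} with $E_j=h^jH^0(Y,L-jG)^n$ and
\[
W_j=h^{dj}W(dL-djG),\qquad W_j'=h^{dj+1}W(dL-(dj+1)G).
\]
For $0\leq j<J$, it follows from \eqref{eq:kodaira} that
\[
E_j/E_{j+1}\cong H^0(H,L-jG)^n,\qquad W_j/W_j'\cong H^0(H,d(L-jG))^R.
\]
The induced system is the one attached to $H$ and $(L-jG)|_H$. Since $L-jG$ is admissible, it has slope at least $(1-\ve)b/d^{r-1}$, by the induction hypothesis. Moreover $c(B;E_J)=c(B')$, the latter being formed with respect to $\Phi_{L'}$. Hence
\begin{equation}\label{eq:gain}
c(B)\geq c(B')+\frac{(1-\ve)b}{d^{r-1}}\sum_{0\leq j<J}\delta_{dj}.
\end{equation}

We have $dL-iG\succeq de_*$ for $0\leq i\leq dJ$, so Corollary \ref{c:restrict} applies at all of these indices with $\ve$ in place of $\eta$. If $i\leq d(J-1)$ and $j=\lceil i/d\rceil$, it gives $\delta_{dj}\geq(1-\ve)^d\delta_i$, and each $j$ arises from at most $d$ values of $i$. Fewer than $d$ further indices occur in \eqref{eq:loss}, and for these $\delta_i\leq\ve\dim B$. Combining \eqref{eq:loss} and \eqref{eq:gain}, we conclude that
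\begin{equation}\label{eq:descent}
c(B)-c(B')\geq\frac{(1-\ve)^{d+1}b}{d^r}\left(\dim B-\dim B'-d\ve\dim B\right).
\end{equation}

Put $D_1=R\nu(de_*+1)^r$ and $D_0=\lceil D_1/\ve\rceil$. Choose $e_0$ to be at least $e_*$ and $m_0(r,\nu,\frac{1}{D_0+1})$, and large enough for Lemma \ref{l:small} to apply. Let $L$ be as in \eqref{eq:adm} with $e\geq e_0$, and let $B\subset W(dL)^*$ be an irreducible cone of dimension $D$.

Suppose first that $D>D_0$. We pass from $L$ to $e_*A$ in at most $t+1$ steps of the above kind, removing the multiples of $G_1,\dots,G_t$ and then $(e-e_*)A$. Every cone that occurs has dimension at most $D$. By \eqref{eq:h0}, the last one has dimension at most $D_1\leq\ve D$. Summing \eqref{eq:descent} over the steps and using \eqref{eq:eps}, we obtain $c(B)\geq(1-\eta)bD/d^r$.

Suppose finally that $D\leq D_0$. We now pass from $L$ to $eA$, removing only the multiples of $G_1,\dots,G_t$. At each step, Corollary \ref{c:restrict} applies with $\frac{1}{D_0+1}$ in place of $\eta$, and so every term of \eqref{eq:loss} vanishes. We therefore arrive at a cone $B'\subset W(deA)^*$ of dimension $D$, and $c(B)\geq c(B')$ by \eqref{eq:gain}. Lemma \ref{l:small} gives $c(B)\geq bD/d^r$. This completes the proof of Theorem \ref{t:slope}. \qed

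\begin{remark}
We end by recording what has not been proved. The argument uses generic smoothness and division by arbitrary positive integers, so it does not recover the results of \cite{BY,mishra} in positive characteristic. Proposition \ref{p:circle} requires the equations of $X$ to have the same degree. When the nef cone of $Y$ is not spanned by finitely many globally generated line bundles, we do not know whether \eqref{eq:L} can be replaced by the condition that $L-e_0A$ is nef. Lastly, although the bound $n>2d^r$ is optimal for the class of all $r$-folds, Proposition \ref{p:sharp} leaves room for the two values $n\in\{2d^r-1,2d^r\}$ when $K_Y\cdot A^{r-1}\leq 0$. For $\PP^r$ with $r\geq 2$, the second value is covered by Theorem \ref{t:general}(ii), but we do not claim that the bound there is optimal for each fixed $e$.
\end{remark}

\end{document}
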